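\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ques*}{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Nm}{\operatorname{Nm}}

\begin{document}

\title{On rational points of varieties of general type over Hilbert class field towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bombieri--Lang conjecture does not extend from number fields to their everywhere unramified extensions. There are a number field $K$ and a smooth projective variety of general type over $K$, of dimension between $5$ and $8$, whose points over the $2$-class field tower of $K$ are Zariski dense. For a Fermat hypersurface of any degree and of even dimension at least $8$, the non-degenerate points over a suitable class field tower have a Zariski closure of codimension at most $3$. The proof constructs polynomially dense sets of algebraic integers in a Golod--Shafarevich tower whose ratios are units outside a fixed finite set of primes, and counts their additive relations.
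\end{abstract}

\maketitle

\section{Introduction}

The Bombieri--Lang conjecture predicts that the points of a positive-dimensional variety of general type over a number field are never Zariski dense. In Lang's stronger form \cite{Lang}, all but finitely many of them lie in the \textit{special set}, the Zariski closure of the union of the images of all non-constant rational maps from abelian varieties. For curves, both statements are Faltings's theorem.

Such statements easily fail over infinite extensions, even when only finitely many primes ramify. If $\zeta\neq1$ runs through the roots of unity of $2$-power order, the identities $\zeta+(1-\zeta)=1$ give infinitely many points on the Fermat curve of degree $d$ over an extension of $\Q$ unramified outside $2d$. This construction needs unbounded ramification at $2$.

In this paper we allow no ramification at all. For a number field $K$, let $K_\infty$ be its \textit{Hilbert class field tower}, that is, its maximal everywhere unramified prosolvable extension, and let $K_\infty^{(2)}\subset K_\infty$ be the maximal everywhere unramified pro-$2$ extension. Golod and Shafarevich \cite{GS} showed that these fields can have infinite degree.

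\begin{ques*}
Does the Bombieri--Lang conjecture hold over $K_\infty$ for every number field $K$?
\end{ques*}

We show that it does not.

\subsection*{Motivation}

The field $K_\infty$ resembles a number field in several ways. It contains finitely many roots of unity, it has finitely many subfields of each degree, and the root discriminants of its finite subextensions are bounded. The last property means that the discriminant term in Vojta's conjectural height inequality is bounded on $K_\infty$, just as it is on $K$.

Earlier work on the arithmetic of varieties in class field towers has concentrated on abelian varieties. Mazur--Rubin \cite[Theorem 2.19]{MR} and Lim--Murty \cite{LM} studied the growth of Selmer groups and of fine Selmer groups in $p$-class field towers. To our knowledge, no positive-dimensional variety of general type was known to have a dense set of points over an unramified extension of a number field.

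The closest earlier work comes from additive combinatorics. Following the disproof of the unit distance conjecture by means of class field towers (see \cite{Remarks,Sawin}), Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} used units of totally real fields of bounded root discriminant to show that a linear equation in sufficiently many unknowns can have exponentially many solutions in terms of the rank of a multiplicative group. The idea of finding additive relations by the pigeonhole principle in such fields is theirs, although we do not use their theorem. We need more precise information: a small explicit number of unknowns, the dimension of the Zariski closure of the solutions, and control of the ramification created by extracting roots.

\subsection*{Main results and applications}

A solution of $x_1+\cdots+x_N=0$ is called \textit{non-degenerate} if no non-empty proper subsum vanishes. Let
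\[
 X_{m,d}:\quad z_1^d+\cdots+z_{m+2}^d=0
\]
be the Fermat hypersurface of dimension $m$ and degree $d$. It is smooth, and it is of general type when $d>m+2$. We call a point of $X_{m,d}$ non-degenerate if $(z_1^d,\ldots,z_{m+2}^d)$ is non-degenerate.

\begin{thm}\label{main}
Let $m\geq8$ and $d\geq1$. There exist a number field $K$ and a set $P\subset X_{m,d}(K_\infty)$ of non-degenerate points of bounded height with the following properties.
\begin{enumerate}
\item The Zariski closure of $P$ has dimension at least $m-3$ if $m$ is even, and at least $m-4$ if $m$ is odd.
\item There is a constant $c>1$ such that, for infinitely many $n$, the set $P$ contains at least $c^n$ points of degree at most $n$ over $\Q$.
\end{enumerate}
If $d$ is a power of $2$, we may take $P\subset X_{m,d}(K_\infty^{(2)})$.
\end{thm}

The bounds on the dimension do not depend on $d$. Letting $d$ grow, we obtain the answer to the question above.

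\begin{thm}\label{BL}
There exist a number field $K$ and a smooth, projective, geometrically integral variety $Y/K$ of general type, with $5\leq\dim Y\leq8$, such that $Y(K_\infty^{(2)})$ is Zariski dense in $Y$.
\end{thm}

For the strong form of the conjecture, the counterexample can be given by an explicit equation.

\begin{cor}\label{strong}
For every $d\geq81$, there is a number field $K$ such that $X_{8,d}$ has infinitely many $K_\infty$-points outside its special set.
\end{cor}

\begin{proof}
We use the following theorem of Green \cite{Green}. If non-zero entire functions satisfy $f_1^d+\cdots+f_N^d=0$ and $d>N(N-2)$, then the indices can be partitioned into classes in each of which the $f_i$ are proportional and their $d$-th powers sum to zero. For $N\leq10$, this shows that every non-constant entire curve in $X_{8,d}$ lies in the closed set of degenerate points. The image of a non-constant rational map from an abelian variety has a dense subset covered by such curves. Hence the special set consists of degenerate points, and Theorem~\ref{main} applies.
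\end{proof}

\begin{rem}[Scope of the results]
Nothing here contradicts the conjectures over number fields, since the degrees of our points are unbounded. We do not prove that $X_{m,d}(K_\infty)$ is dense in the whole hypersurface, and the variety $Y$ is obtained from a Zariski closure whose equations we do not determine. The method also leaves open whether a curve of genus at least $2$ can have infinitely many points over an unramified extension of a number field.
\end{rem}

\subsection*{The obstruction to the classical method and the proof strategy}

The standard way to produce points on $X_{m,d}$ with controlled ramification is to take $d$-th roots of solutions of an $S$-unit equation. Over a number field, such an equation has only finitely many non-degenerate solutions up to scaling \cite{Evertse}. Erd\H{o}s, Stewart and Tijdeman \cite{EST} obtained many solutions by applying the pigeonhole principle to smooth numbers, but their set $S$ grows with the number of solutions. For our purpose the set of rational primes has to stay fixed.

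We therefore let the field grow instead. We choose a tower in which about $s$ primes ramify and about $s^2$ small primes have residue degree at most $2$. In a layer of degree $n$, the products of prime ideals above these small primes are so numerous that the cost of passing from ideals to elements is negligible. This gives about $B^{n/4}$ algebraic integers with all conjugates bounded by $B$, where $B$ is independent of $n$.

Sums of $k$ of these integers take at most about $B^n$ values, so many of the sums coincide once $k\geq5$. A moment inequality shows that almost all of the resulting relations are non-degenerate, and their number forces their Zariski closure to be large. Finally, the local degrees at the small primes are bounded throughout the tower. One finite base change therefore absorbs the ramification of all the required $d$-th roots.

\subsection*{Organization and audience}

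We assume only basic algebraic number theory and birational geometry. Section~2 constructs the tower and the sets of integers. Section~3 counts their additive relations. Section~4 removes the ramification and proves Theorems~\ref{main} and~\ref{BL}.

\subsection{Notations and conventions}
All algebraic extensions of $\Q$ lie in a fixed algebraic closure $\overline{\Q}$. For a number field $L$, we write $\cO_L$ for its ring of integers, $d_L$ for the absolute value of its discriminant, and $\Nm$ for the norm of an ideal. The \textit{house} $\|x\|$ of an algebraic number $x$ is the largest absolute value of its conjugates. Heights are absolute logarithmic Weil heights. Thus a projective point whose coordinates are algebraic integers of house at most $B$ has height at most $\log B$. We write $\Q_{p^2}$ for the unramified quadratic extension of $\Q_p$. The words ``everywhere unramified'' include the infinite places.

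\section{Class field towers}

In this section, we construct the tower and a large set of small integers in each of its layers.

\subsection{A tower with many primes of small residue degree}\label{tower}

Let $s\geq41$ be an integer and put $t=\lfloor s^2/5\rfloor$. Let $R$ be the set of the first $t$ primes, and let $T$ be the set of the first $s$ primes which are congruent to $1$ modulo $4$ and do not belong to $R$. Put
\[
 \Delta=\prod_{q\in T}q^{1/2},\qquad F=\Q(\Delta).
\]
Then $F$ is a real quadratic field of root discriminant $\Delta$.

The next proposition is an instance of the method of cutting towers of Hajir, Maire and Ramakrishna \cite{HMR}. Squares of Frobenius elements are used in the same way in \cite{Sawin}.

\begin{prop}\label{GS}
There is an infinite totally real Galois pro-$2$ extension $\cL/\Q$ containing $F$ such that:
\begin{enumerate}
\item $\cL/F$ is everywhere unramified;
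\item every $p\in R$ is unramified in $\cL$, with residue degree at most $2$.
\end{enumerate}
In particular, $d_L\leq\Delta^{[L:\Q]}$ for every number field $L\subset\cL$.
\end{prop}

\begin{proof}
Let $G_T$ be the Galois group of the maximal totally real pro-$2$ extension of $\Q$ unramified outside $T$. Its Frattini quotient is the Galois group of $\Q(\sqrt q:q\in T)$, so $G_T$ has generator rank $s$. By Shafarevich's bound \cite[Chapter 11]{Koch}, its relation rank is at most $s+1$.

For $q\in T$, let $\tau_q$ be a generator of an inertia group at $q$; this group is tame, hence procyclic. For $p\in R$, let $\sigma_p$ be a Frobenius element at $p$. Let $G$ be the quotient of $G_T$ by the closed normal subgroup generated by all the $\tau_q^2$ and $\sigma_p^2$. These elements lie in the Frattini subgroup. Thus $G$ has generator rank $s$ and relation rank at most
\[
 2s+1+t\leq s^2/4.
\]
By the Golod--Shafarevich theorem \cite[Chapter 7]{Koch}, a finite $2$-group of generator rank $s$ has relation rank greater than $s^2/4$. Hence $G$ is infinite.

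Let $\cL$ be the field with Galois group $G$. It contains $F$ and satisfies (2). The inertia groups at $q\in T$ have order at most $2$ and act non-trivially on $F$, which gives (1).
\end{proof}

We write $\cU$ for the group of elements of $\cL^\times$ which are units at all finite places not lying above $R$.

\subsection{Large sets of small integers}

We keep the notation of the previous subsection and take $s$ large.

\begin{prop}\label{dense}
Let $C\geq1$. For every sufficiently large $s$, there is a real number $B>1$ with the following property. For every finite Galois extension $L/\Q$ inside $\cL$, of degree $n\geq2$, there is a set $A\subset\cO_L\setminus\{0\}$ such that:
\begin{enumerate}
\item $x/x'\in\cU$ for all $x,x'\in A$;
\item $\|x\|\leq B$ for all $x\in A$;
\item $|A|\geq(CB)^{2n/9}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $y=s^2(\log s)^2$ and $u=\lfloor s\log s\rfloor$. For large $s$ we have $u\leq t$, and the prime number theorem in arithmetic progressions shows that all primes in $R\cup T$ are at most $y$. In particular, $\log\Delta=O(s\log s)$. We take
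\[
 B=y^u\Delta^{1/2}.
\]

The degree $n$ is even. For each $p\in R$, the ideal $p\cO_L$ is a product of $n/2$ pairwise coprime ideals of norm $p^2$: we take its prime factors if the residue degree is $2$, and we group them in pairs if it is $1$. This gives $tn/2$ pairwise coprime proper ideals of norm at most $y^2$. Let $\mathcal I$ be the set of products of exactly $un/2$ distinct ones among them. Then
\[
 |\mathcal I|=\binom{tn/2}{un/2}\geq(t/u)^{un/2},
 \qquad
 \Nm(\mathfrak a)\leq y^{un}\quad(\mathfrak a\in\mathcal I).
\]

An ideal $\mathfrak a\in\mathcal I$ is a lattice of covolume $\Nm(\mathfrak a)\sqrt{d_L}$ in $\mathbb R^n$. By Minkowski's theorem, it contains an element $x_{\mathfrak a}\neq0$ with
\[
 \|x_{\mathfrak a}\|^n\leq\Nm(\mathfrak a)\sqrt{d_L}\leq B^n.
\]
Write $(x_{\mathfrak a})=\mathfrak a\,\mathfrak b_{\mathfrak a}$. Then $\mathfrak b_{\mathfrak a}$ is an integral ideal of norm at most $\sqrt{d_L}\leq\Delta^{n/2}$.

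The number of integral ideals of norm at most $X$ is at most $X^2\zeta_L(2)\leq2^nX^2$. Hence there are at most $(2\Delta)^n$ possibilities for $\mathfrak b_{\mathfrak a}$. Let $\mathfrak b$ be one which occurs most often, and put
\[
 A=\{x_{\mathfrak a}:\mathfrak a\in\mathcal I,\ \mathfrak b_{\mathfrak a}=\mathfrak b\}.
\]
Conditions (1) and (2) hold by construction. Distinct ideals $\mathfrak a$ with $\mathfrak b_{\mathfrak a}=\mathfrak b$ give distinct elements, so
\[
 \frac{\log|A|}{n}\geq\frac u2\log\frac tu-\log(2\Delta)
 =\Bigl(\frac12+o(1)\Bigr)s(\log s)^2.
\]
On the other hand,
\[
 \log(CB)=(2+o(1))\,s(\log s)^2.
\]
Both error terms tend to zero as $s\to\infty$ and are independent of $L$. Since $1/4>2/9$, condition (3) holds for large $s$.
\end{proof}

\section{Unit equations}

In this section, we show that the sets of Proposition~\ref{dense} satisfy many non-degenerate additive relations.

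\subsection{Three counting lemmas}

The first lemma is a statement about arbitrary abelian groups.

\begin{lem}\label{energy}
Let $A$ be a non-empty finite set of non-zero elements of an abelian group $M$. Let $k\geq2$ and $N=2k$. Suppose that the sums of $k$ elements of $A$ take at most $Z$ values, and that
\[
 |A|\geq2^{N+1}Z^{1/k}.
\]
Then the equation $x_1+\cdots+x_N=0$ has at least $|A|^N/(2Z)$ non-degenerate solutions in $A^k\times(-A)^k$.
\end{lem}

\begin{proof}
Give the compact dual group $\widehat M$ its Haar probability measure, and put
\[
 f(\theta)=\frac1{|A|}\sum_{x\in A}\theta(x),
 \qquad
 \mu_j=\int_{\widehat M}|f(\theta)|^j\,d\theta.
\]
Choose $(x_1,\ldots,x_N)$ uniformly at random in $A^k\times(-A)^k$. By orthogonality, the whole sum vanishes with probability $\mu_N$, and a given subsum with $j$ terms vanishes with probability at most $\mu_j$. We also have $\mu_2=1/|A|$. Since $\mu_N$ is the probability that two independent sums of $k$ elements of $A$ agree, the Cauchy--Schwarz inequality gives $\mu_N\geq1/Z$.

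In a degenerate solution, two complementary subsums vanish. Each has at least two terms, because $0\notin A$. Complementary subsums are independent, so the probability of a degenerate solution is at most
\[
 2^N\max_{2\leq j\leq N-2}\mu_j\mu_{N-j}.
\]
By H\"older's inequality, $\log\mu_j$ is a convex function of $j$. Hence the maximum is attained at $j=2$. The same inequality gives $\mu_{N-2}\leq\mu_N^{1-1/k}\leq Z^{1/k}\mu_N$. The probability of a degenerate solution is therefore at most
\[
 \frac{2^NZ^{1/k}}{|A|}\,\mu_N\leq\frac{\mu_N}2.
\]
Thus a non-degenerate solution occurs with probability at least $\mu_N/2\geq1/(2Z)$.
\end{proof}

\begin{lem}\label{box}
A totally real field of degree $n$ contains at most $(2X+1)^n$ algebraic integers of house at most $X$.
\end{lem}

\begin{proof}
A non-zero algebraic integer has house at least $1$. Hence the open cubes of side $1$ in $\mathbb R^n$ centred at the integers in question are disjoint. They all lie in a cube of side $2X+1$.
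\end{proof}

The last lemma is the usual Schwartz--Zippel bound.

\begin{lem}\label{SZ}
Let $V\subset\mathbb A^N_{\overline\Q}$ be a closed subset of dimension $e$. There is a constant $c_V$ such that $|V\cap S^N|\leq c_V|S|^e$ for every non-empty finite set $S\subset\overline\Q$.
\end{lem}

\begin{proof}
We may assume that $V$ is irreducible, and we prove the bound with $c_V=\deg V$ by induction on $e$. The case $e=0$ is clear. If $e>0$, some coordinate $x_i$ is non-constant on $V$. For $a\in S$, the components of $V\cap\{x_i=a\}$ have dimension $e-1$, and their degrees add up to at most $\deg V$ by B\'ezout's theorem. We apply the induction hypothesis and sum over $a$.
\end{proof}

\subsection{The Zariski closure of the solutions}

For $N\geq3$, let $\Sigma_N$ be the set of points $(x_1:\cdots:x_N)\in\mathbb P^{N-1}(\cL)$ which are non-degenerate solutions of $x_1+\cdots+x_N=0$ and satisfy $x_i/x_j\in\cU$ for all $i,j$. This set depends on $s$.

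\begin{thm}\label{unit}
Let $N\geq10$. For every sufficiently large $s$, there is a subset $\Sigma\subset\Sigma_N$ of bounded height such that:
\begin{enumerate}
\item the Zariski closure of $\Sigma$ has dimension at least $N-5$ if $N$ is even, and at least $N-6$ if $N$ is odd;
\item there is a constant $c_0>1$ such that $|\Sigma\cap\mathbb P^{N-1}(L)|\geq c_0^{[L:\Q]}$ for every finite Galois extension $L/\Q$ inside $\cL$ of sufficiently large degree.
\end{enumerate}
\end{thm}

\begin{proof}
\textit{1. The even case.}
Write $N=2k$, so that $k\geq5$. We apply Proposition~\ref{dense} with $C=N+1$, and let $\Sigma$ be the set of points of $\Sigma_N$ of height at most $\log B$.

Let $L$, $n$ and $A$ be as in that proposition. A sum of $k$ elements of $A$ has house at most $kB$. By Lemma~\ref{box}, these sums take at most $Z=(CB)^n$ values. We have $|A|\geq Z^{2/9}$, and hence
\[
 |A|\,Z^{-1/k}\geq Z^{2/9-1/5}=Z^{1/45}.
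\]
The right-hand side tends to infinity with $n$. For large $n$, Lemma~\ref{energy} therefore gives at least
\begin{equation}\label{count}
 \frac{|A|^N}{2Z}\geq\frac12|A|^{N-9/2}
\end{equation}
non-degenerate solutions with coordinates in $A\cup(-A)$. Each of them defines a point of $\Sigma$.

Let $w$ be the dimension of the Zariski closure of $\Sigma$. The affine cone over this closure has dimension $w+1$ and does not depend on $L$. By Lemma~\ref{SZ}, it contains $O(|A|^{w+1})$ points with coordinates in $A\cup(-A)$. Since $\cL$ is infinite, we can let $n$, and hence $|A|$, tend to infinity. Comparison with \eqref{count} gives $w+1\geq N-9/2$. As $w$ is an integer, we obtain $w\geq N-5$.

At most $|A|$ of the solutions counted in \eqref{count} define the same projective point. For large $n$, they thus give at least $|A|\geq(CB)^{2n/9}$ points of $\Sigma\cap\mathbb P^{N-1}(L)$. This proves (2).

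\textit{2. The odd case.}
Let $\Sigma'\subset\Sigma_{N-1}$ be the set given by the even case. We take $s$ so large that $R$ contains all primes up to $2^N$. For an integer $a$ with $2\leq a\leq2^N$, consider the linear embedding
\[
 \iota_a(x_1:\cdots:x_{N-1})
 =(x_1:\cdots:x_{N-2}:ax_{N-1}:(1-a)x_{N-1}).
\]
Both $a$ and $1-a$ belong to $\cU$.

Suppose that $x\in\Sigma'$ and that $\iota_a(x)$ has a vanishing non-empty proper subsum. Since $x$ is non-degenerate, this subsum contains exactly one of the last two coordinates. Passing to the complementary subsum if necessary, we find
\[
 a=-\sum_{i\in I}x_i/x_{N-1}
 \quad\text{for some } I\subset\{1,\ldots,N-2\}.
\]
This excludes at most $2^{N-2}$ values of $a$. Hence we can choose $a(x)$ with $\iota_{a(x)}(x)\in\Sigma_N$. Let $\Sigma$ be the set of these points. It has bounded height, and the map $x\mapsto\iota_{a(x)}(x)$ is injective, so (2) holds. Since $a(x)$ takes finitely many values, it is constant on a subset of $\Sigma'$ whose closure has dimension at least $(N-1)-5$. This proves (1).
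\end{proof}

\begin{rem}
The field $\cL$ lies in the $2$-class field tower of the real quadratic field $F$. Thus the finiteness theorem for non-degenerate solutions of $S$-unit equations \cite{Evertse} fails over this tower for equations with ten terms.
\end{rem}

\section{Rational points}

In this section, we pass from unit equations to projective varieties and prove the main results.

\subsection{Removing the ramification}

We keep the notation of Subsection~\ref{tower}. The following is a Chevalley--Weil argument of the kind used for generalized Fermat equations in \cite{DG}. Its point is that the field $K$ is the same for all layers of the tower.

\begin{prop}\label{Kummer}
Let $d$ be a positive integer all of whose prime factors belong to $R$. Let $\cL_d$ be the field generated over $\cL$ by all $d$-th roots of all elements of $\cU$. Then there is a number field $K$ such that $\cL_d\subset K_\infty$. If $d$ is a power of $2$, then $\cL_d\subset K_\infty^{(2)}$.
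\end{prop}

\begin{proof}
Choose a quadratic field $F'$ in which all primes of $R$ are inert. For $p\in R$, the subgroup of $d$-th powers in $\Q_{p^2}^\times$ is open and of finite index, and $F'$ is dense in $\Q_{p^2}$. Hence there are finitely many elements $b_1,\ldots,b_r\in F'^\times$ which, for every $p\in R$, represent all classes of $\Q_{p^2}^\times$ modulo $d$-th powers. Let $K$ be the field generated over $FF'$ by $\sqrt{-1}$ and all $d$-th roots of $b_1,\ldots,b_r$. Every completion of $K$ above $p\in R$ contains $\Q_{p^2}$ and all $d$-th roots of all its elements.

We check that $K\cL_d/K$ is everywhere unramified. By Proposition~\ref{GS}(2), every embedding of $\cL$ into $\overline{\Q}_p$, for $p\in R$, has image in $\Q_{p^2}$. Thus the places of $K$ above $R$ split completely in $K\cL_d$. At any other finite place, $d$ and the elements of $\cU$ are units, so $\cL_d/\cL$ is unramified there. The extension $\cL/F$ is unramified as well, and $F\subset K$. Finally, $K$ has no real places.

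The extension $\cL_d/\Q$ is Galois because $\cU$ is Galois stable. The group $\operatorname{Gal}(\cL_d/\cL)$ is an extension of a subgroup of $(\mathbb Z/d\mathbb Z)^\times$ by an abelian group of exponent dividing $d$. Hence $\operatorname{Gal}(K\cL_d/K)$ is prosolvable, and it is pro-$2$ if $d$ is a power of $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $N=m+2$. Choose $s$ so large that Theorem~\ref{unit} applies and that $R$ contains the prime factors of $d$. Let $\Sigma$ be the set given by that theorem, and let $K$ be the field of Proposition~\ref{Kummer}. Let $P$ be the inverse image of $\Sigma$ under the finite surjective morphism
\[
 [d]:\mathbb P^{N-1}\longrightarrow\mathbb P^{N-1},
 \qquad
 (z_1:\cdots:z_N)\longmapsto(z_1^d:\cdots:z_N^d).
\]
Then $P$ consists of non-degenerate points of $X_{m,d}$ of bounded height. For $z\in P$, each $z_i/z_1$ is a $d$-th root of an element of $\cU$. Hence $z$ is defined over $\cL_d$, which lies in $K_\infty$, and in $K_\infty^{(2)}$ if $d$ is a power of $2$.

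The closures of $P$ and $\Sigma$ have the same dimension, so Theorem~\ref{unit}(1) gives (1). A point of $P$ lying above $\mathbb P^{N-1}(L)$ has degree at most $d^{N-1}[L:\Q]$. Thus Theorem~\ref{unit}(2) gives (2), with $c=c_0^{1/d^{N-1}}$.
\end{proof}

\subsection{Varieties of general type}

In this subsection, varieties are taken over $\overline\Q$ unless a field of definition is specified. Let $\bT$ be a torus, and write $[d]$ for its $d$-th power map. We use the following theorem of Iitaka \cite{Iitaka}; see also \cite[Section 5]{Vojta}.

\begin{thm}[Iitaka]\label{Iitaka}
Let $W\subset\bT$ be an irreducible closed subvariety whose stabilizer under translations is finite. Then $W$ is of logarithmic general type. That is, if $\widetilde W\to W$ is a resolution of singularities and $V$ is a smooth projective compactification of $\widetilde W$ whose boundary $D$ is a simple normal crossings divisor, then $K_V+D$ is big.
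\end{thm}

The next consequence is standard, and we include a proof.

\begin{lem}\label{general type}
Let $W$ be as in Theorem~\ref{Iitaka}, with $\dim W>0$. For every sufficiently large $d$, all irreducible components of $[d]^{-1}(W)$ are of general type.
\end{lem}

\begin{proof}
Fix $\widetilde W$, $V$ and $D$ as above. Bigness is an open condition, so $K_V+(1-\varepsilon)D$ is big for some rational $\varepsilon>0$. Let $\chi_1,\ldots,\chi_r$ be a basis of the character group of $\bT$. These functions are units on $\widetilde W$. Hence there is an integer $b\geq1$ such that
\[
 -bD\leq\operatorname{div}(\chi_i)\leq bD
\]
on $V$ for every $i$. We show that every $d\geq b/\varepsilon$ has the required property.

Let $Y_0$ be a component of $[d]^{-1}(W)$. It maps finitely onto $W$. Choose a smooth projective model $Y$ of $Y_0$ such that the induced map $\pi:Y\to V$ is a morphism and $E=(\pi^*D)_{\mathrm{red}}$ has simple normal crossings. Logarithmic forms pull back to logarithmic forms, so $K_Y+E-\pi^*(K_V+D)$ is linearly equivalent to an effective divisor.

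Let $\nu$ be the valuation along a component of $E$. We claim that $\nu(\pi^*\chi_i)\neq0$ for some $i$. Otherwise, the rational map from $Y$ to $\bT$ given by these functions would extend to the valuation ring of $\nu$. As $\widetilde W\to\bT$ is proper, the centre of $\nu$ on $V$ would lie in $\widetilde W$. This is impossible, since it lies in $D$.

Each $\pi^*\chi_i$ is a $d$-th power in the function field of $Y$. For the index $i$ just found, we therefore have
\[
 d\leq|\nu(\pi^*\chi_i)|\leq b\,\nu(\pi^*D).
\]
It follows that $\varepsilon\pi^*D\geq E$. Consequently, $K_Y$ is $\Q$-linearly equivalent to the sum of $\pi^*(K_V+(1-\varepsilon)D)$ and an effective $\Q$-divisor. Since $\pi$ is dominant and generically finite, $K_Y$ is big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BL}]
We apply Theorem~\ref{unit} with $N=10$, and fix $s$ and $\Sigma$. The set $\Sigma$ lies in the torus $\bT\subset\mathbb P^9$ where all coordinates are non-zero. Let $W$ be an irreducible component of largest dimension of the closure of $\Sigma$ in $\bT$. Then $\Sigma\cap W$ is dense in $W$. Moreover, $W$ lies in the hyperplane $x_1+\cdots+x_{10}=0$, and $5\leq\dim W\leq8$.

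We claim that the stabilizer of $W$ is finite. If not, it contains the image of a cocharacter $\lambda\mapsto(\lambda^{a_1}:\cdots:\lambda^{a_{10}})$, where the integers $a_i$ are not all equal. For $x\in\Sigma\cap W$, we then have $\sum_i\lambda^{a_i}x_i=0$ for every $\lambda\neq0$. The coefficient of $\lambda^{a_1}$ is a vanishing non-empty proper subsum, which contradicts the non-degeneracy of $x$.

The variety $W$ has been chosen before $d$. We now take $d$ to be a power of $2$ so large that Lemma~\ref{general type} applies. Since $2\in R$, Proposition~\ref{Kummer} gives a number field $K$ with $\cL_d\subset K_\infty^{(2)}$.

Let $Y_0$ be an irreducible component of $[d]^{-1}(W)$. It is of general type and maps finitely onto $W$. The points of $Y_0$ above $\Sigma\cap W$ are therefore dense in $Y_0$, and they are all defined over $\cL_d$. It follows that $Y_0$ is defined over $\cL_d$, and hence over a finite extension of $K$ inside $K_\infty^{(2)}$. We replace $K$ by this extension. The field $K\cL_d$ is still an everywhere unramified pro-$2$ extension of $K$, so the inclusion $\cL_d\subset K_\infty^{(2)}$ is preserved.

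Let $Y$ be a smooth projective model of $Y_0$ over $K$. It is geometrically integral, of general type, and of dimension $\dim W$. Since $Y$ and $Y_0$ have isomorphic dense open subsets over $K$, the set $Y(K_\infty^{(2)})$ is Zariski dense in $Y$.
\end{proof}

\end{document}
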